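# The volume conjecture for quantum Teichmüller intertwiners: the upper bound, punctured torus bundles, and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonahon, Wong and Yang conjectured that the trace of the quantum Teichmüller intertwiner of a pseudo-Anosov map, at $q=e^{2\pi i/n}$, grows like $e^{n\,\mathrm{Vol}/4\pi}$. We prove the upper bound, with the conjectured constant, for every diffeomorphism of a punctured surface. For every hyperbolic once-punctured torus bundle we decide exactly when this rate is attained. It is attained whenever the monodromy has odd trace. For the monodromy $L^2R^2$ the conjecture is false, even at the hyperbolic character.

## 1. Introduction

Throughout, $n$ is odd, $q=e^{2\pi i/n}$, and
$$\operatorname{gr}(s_n)=\limsup_{n\to\infty}\frac{4\pi}{n}\log|s_n|.$$
Let $S$ be an oriented punctured surface with $\chi(S)<0$, other than the thrice-punctured sphere. Let $\varphi$ be an orientation-preserving diffeomorphism with mapping torus $M_\varphi$. Write $\mathrm{Vol}(M_\varphi)$ for its simplicial volume times the volume $v_3$ of the regular ideal tetrahedron. For pseudo-Anosov $\varphi$ this is the hyperbolic volume.

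Choose flips of ideal triangulations $\lambda_0\to\dots\to\lambda_N$ with $\varphi(\lambda_N)=\lambda_0$. Nonzero complex shear weights on $\lambda_0$ are *nondegenerate* if the weight $X_t$ of the edge removed by the $t$-th flip is never $-1$. They are *periodic* if, in addition, $\varphi$ carries the final weights to the initial ones. For pseudo-Anosov $\varphi$, periodic weights realize the hyperbolic character and a dense open subset of its component of $\varphi$-invariant characters.

Periodic weights and $\varphi$-invariant puncture weights determine an irreducible representation of the Chekhov–Fock algebra [BL]. Liu's coordinate changes [Liu], followed by $\varphi$, carry it to an isomorphic representation. Let $\Lambda_n$ be the intertwiner, normalized by $|\det\Lambda_n|=1$. It agrees with the skein algebra intertwiner [BWY1, Theorem 16], and is closely related to the Baseilhac–Benedetti invariants [GY2]. The opposite convention for its direction replaces $\varphi$ by $\varphi^{-1}$.

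**Conjecture** [BWY1]. *Let $\varphi$ be pseudo-Anosov, let the character lie in the component of a hyperbolic character, and let the puncture weights be $e^{\theta_v/n}+e^{-\theta_v/n}$ with $\theta_v$ fixed. Then $\frac{4\pi}{n}\log|\operatorname{Tr}\Lambda_n|\to\mathrm{Vol}(M_\varphi)$.*

**Previous results.** The conjecture is known for the figure-eight knot complement [BWY2], with variants in [PW, BBA]. Pandey [P] proved it for four-punctured sphere bundles with $2k$ tetrahedra and volume greater than $2(k-1)v_3$. A result for once-punctured torus bundles under a similar volume hypothesis is announced in [BWY1]; see [PW]. Garoufalidis and Yu [GY1] relate the conjecture to quantum modularity.

For general $\varphi$, I know of no bound better than the elementary $\operatorname{gr}(\operatorname{Tr}\Lambda_n)\le Nv_3$. For Turaev–Viro invariants, growth is bounded by a non-sharp multiple of the simplicial volume [DK].

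**Theorem A.** *For every $S$, every $\varphi$, all periodic weights and every sequence of invariant puncture weights,*
$$\operatorname{gr}(\text{spectral radius of }\Lambda_n)\le \mathrm{Vol}(M_\varphi).$$
*In particular $\operatorname{gr}(\operatorname{Tr}\Lambda_n)\le\mathrm{Vol}(M_\varphi)$.*

Now let $S$ be the once-punctured torus and $\varphi$ pseudo-Anosov. Use the flips along the axis of $\varphi$ in the Farey tessellation. Encode the cyclic $L/R$ word by signs $\epsilon_t$, where $\epsilon_t$ is the letter between flips $t$ and $t+1$. Define a symmetric integer matrix $G$ and a vector $b$ by
$$(Gx)_t=\epsilon_{t-1}x_{t-1}+\Big(1-\frac{\epsilon_{t-1}+\epsilon_t}{2}\Big)x_t+\epsilon_tx_{t+1},\qquad b_t=\frac{\epsilon_{t-1}-\epsilon_t}{2}.$$
Fix a logarithm $\theta$ of the product of the three edge weights. The conjecture concerns the representation in which the central Weyl-ordered product of the three generators acts by $e^{\theta/n}$. On the component of the hyperbolic weights, we show that there are logarithms $A_t$ of the $X_t$ with
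$$1+X_t=(-1)^{G_{tt}}\,e^{(GA+\theta b)_t/2}.\tag{1}$$
For $\iota=\pm i$ put
$$c(\iota)=\sum_{a\in\{0,1\}^N,\ Ga\in2\mathbb Z^N}\iota^{\,a\cdot Ga/2}\;e^{-a\cdot(GA+\theta b)/4}\prod_{t:\,a_t=1}\big(1-\iota e^{A_t/2}\big).$$

**Theorem B.** *For periodic weights in this component, let $n\to\infty$ with $i^n=\iota$. If $c(\iota)\neq0$, then $\frac{4\pi}{n}\log|\operatorname{Tr}\Lambda_n|\to\mathrm{Vol}(M_\varphi)$. If $c(\iota)=0$, then $\operatorname{gr}(\operatorname{Tr}\Lambda_n)<\mathrm{Vol}(M_\varphi)$.*

**Corollary C.**

1. *If $\varphi\in SL_2(\mathbb Z)$ is pseudo-Anosov with odd trace, the conjecture holds for all such weights and all $\theta$.*
2. *For $\varphi=L^2R^2$, the hyperbolic character and $\theta=2\pi i$, the limit in the conjecture does not exist.*

The cancellations reported in [BWY1] occur off the hyperbolic component, and the conjecture was formulated to exclude them. Part 2 shows that cancellation also occurs on it. We do not prove a lower bound for other surfaces, and we treat only characters given by periodic weights.

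**Method.** Section 2 proves a saddle point theorem for sums of quantum dilogarithms that needs no explicit contour. For a general triangulation, degenerate solutions of the gluing equations prevent us from applying it directly. In Section 3 we remove them by inserting powers of cluster variables. The quantum Laurent phenomenon shows that this hardly changes the growth rate. Section 4 treats the torus.

We write $\operatorname{vol}(X)=D(-1/X)=D(1+X)$, where $D$ is the Bloch–Wigner function. This is the signed volume of the tetrahedron of a flip with weight $X$.

## 2. A saddle point theorem

From now on $\iota=i^n$ is fixed. Put $L(x)=-\mathrm{Li}_2(-e^x)$ and $y=e^{nx/2}$. Faddeev's quantum dilogarithm $\Phi$, with $\hbar=2/n$ in the notation of [FG], is meromorphic with poles only on $-i(\pi,\infty)$. It satisfies
$$\Phi(x+4\pi i/n)=(1+qe^x)\Phi(x),\qquad \Phi(x+2\pi i)=(1+\iota y)\Phi(x),\tag{2}$$
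and $\Phi(x)=e^{nL(x)/4\pi i}(1+o(1))$ locally uniformly in $|\operatorname{Im}x|<\pi$.

Iterating the first equation gives two further facts.

* If $\operatorname{Im}x_0=\pi$ and $\delta>0$, then $\frac{4\pi}{n}\log|\Phi|\le\operatorname{Im}L(x_0)+\delta$ near $x_0$ for large $n$.
* On a lattice $\{y=y^0\}$ with $(y^0)^2\ne0,-1$, uniformly for bounded $x$,
$$\frac{4\pi}{n}\log|\Phi(x)|=\int_0^{\operatorname{Im}x}\log|1+e^{is}|\,ds+o(1).\tag{3}$$
This integral is periodic, with mean $0$ and maximum $v_3$.

Let $x=\rho+i\alpha\in\mathbb C^d$, $y_j=e^{nx_j/2}$ and $J\subset\{1,\dots,d\}$. Fix a quadratic polynomial $Q$ and a linear form $\ell$, and put
$$g_0=e^{nQ(x)/4\pi i+\ell(x)}\prod_{j\in J}\Phi(x_j).$$
We sum $g_0$ over lattices $\{y=y^0\}$, where $y^0\in(\mathbb C^*)^d$ and $(y_j^0)^2\ne-1$ for $j\in J$. There are two cases.

* **Damped.** The quadratic part of $\operatorname{Im}Q(i\alpha)$ is negative definite. Here $S_n$ is any finite linear combination of such sums, with coefficients independent of $n$. Put $\Gamma=0$.
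* **Periodic.** $Q$ is a real quadratic form, $2\operatorname{Hess}Q$ is integral, and $g_0$ is periodic on $\{y=y^0\}$ under $\Gamma=4\pi i\mathbb Z^d$. Here $S_n$ is the sum over $\{y=y^0\}/\Gamma$.

Define integers $a_j=a_j(x)$ by $\alpha_j-2\pi a_j\in(-\pi,\pi]$. For $m\in\mathbb Z^d$ put
$$V_m(x)=Q(x)+\sum_{j\in J}L(x_j-2\pi ia_j)+2\pi i\,m\cdot x.$$
A *critical point* is a pair $(x,m)$, modulo $\Gamma$, with $e^{x_j}\neq-1$ for $j\in J$ and $dV_m(x)=0$. Its *height* is $\operatorname{Im}V_m(x)$. Let $w_{j,a}$ be the value at $y_j=y_j^0$ of $\Phi(x_j)/\Phi(x_j-2\pi ia)$, which is a rational function of $y_j$.

**Proposition 1.** *Assume that for some $t_0$:*

* *every critical point of height $\ge t_0$ is nondegenerate and has $\alpha_j\notin\pi+2\pi\mathbb Z$ for $j\in J$;*
* *outside a compact subset of $\mathbb C^d/\Gamma$, the quantity $(1+|x|)|dV_m(x)|$ has a positive lower bound, uniform in $m$, wherever $\operatorname{Im}V_m\ge t_0$. Here $|x|$ is the distance to $\Gamma$.*

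*(a) If these critical points have distinct heights, then either $\operatorname{gr}(S_n)\le t_0$, or $\frac{4\pi}{n}\log|S_n|$ converges to one of their heights.*

*(b) In the periodic case with $J=\{1,\dots,d\}$, suppose they all have the same height $t>t_0$ and satisfy $0<\alpha_j-2\pi a_j<\pi$. Then for some $\delta>0$,*
$$S_n=\pm\Big(\frac n{4\pi i}\Big)^d\sum_{(x,m)}\int_{\Delta}e^{nQ/4\pi i+\ell}\,(y/y^0)^m\prod_jw_{j,a_j}\Phi(x_j-2\pi ia_j)\,dx+O(e^{n(t-\delta)/4\pi}).$$
*The sum is over these critical points. Each $\Delta$ is a small steepest descent disc, oriented by its intersection with the plane $\alpha=\mathrm{const}$.*

The second hypothesis is Cerami's compactness condition. The passage between finite sums and integrals is in the spirit of [GK].

**Proof.** The hypotheses imply that there are finitely many critical points of height $\ge t_0$.

*Step 1: coefficients.* Let $\mathcal R=g_0\cdot\bigotimes_j\mathbb C(y_j)$. Treating the $y_j$ as indeterminates makes this vector space independent of $n$. At a point $x$, write $g\in\mathcal R$ as
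$$g=e^{nQ/4\pi i+\ell}\prod_{j\in J}\Phi(x_j-2\pi ia_j)\cdot R(y).$$
Call $g$ *admissible at $x$* if $R$ is a Laurent polynomial in $y_j$ whenever $\rho_j=0$. By (2), $\Phi(x)$ is a polynomial multiple of $\Phi(x-2\pi i)$. Hence admissibility is an open condition, and it is preserved when $\alpha_j$ increases.

Expand $R=\sum r_my^m$, in ascending powers of $y_j$ if $\rho_j<0$ and descending powers if $\rho_j>0$. Put
$$f_g(x)=\max\{\operatorname{Im}V_m(x):r_m\neq0\}.$$
This function is continuous, including where $a_j$ jumps, because $\operatorname{Im}L(s+\pi i)-\operatorname{Im}L(s-\pi i)=2\pi\max(s,0)$ for real $s$. If $g$ is admissible at $x$ and $\delta>0$, then near $x$, for large $n$, it is holomorphic and bounded by $e^{n(f_g(x)+\delta)/4\pi}$.

An *admissible form* is a $\Gamma$-invariant $\mathcal R$-valued form that near each $x$ is a finite sum $\sum\beta_i\otimes g_i$, with $\beta_i$ smooth and $g_i$ admissible at $x$. The differential $d$ acts on the $\beta_i$. The *coefficients* at $x$ are the elements of the smallest subspace in which the germ takes values. The *height* at $x$ is the maximum of $f_g(x)$ over the coefficients. It is upper semicontinuous.

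*Step 2: the sum is an integral.* Choose a smooth $\chi$, supported in $(-\pi,2\pi)$ and equal to $1$ on $[0,\pi]$, with $\sum_a\chi(s-2\pi a)=1$. Choose a compactly supported $\kappa$ equal to $1$ near $0$. Let $\nu=0$ in the damped case and $\nu=-(\operatorname{Hess}Q)\alpha$ in the periodic case. Put
$$h_j=\kappa(\rho_j)\sum_{a,m\in\mathbb Z}\chi(\alpha_j-2\pi a)\,\chi(\nu_j-2\pi m)\,\frac{w_{j,a}\Phi(x_j-2\pi ia)\,(y_j/y_j^0)^m}{y_j/y_j^0-1},$$
omitting $w\Phi$ if $j\notin J$. Let
$$\omega_0=e^{nQ/4\pi i+\ell}\,dh_1\wedge\dots\wedge dh_d.$$
The numerators in $h_j$ agree at $y_j=y_j^0$, so the pole cancels in $dh_j$ near $\rho_j=0$. The choice of $\nu$ and the periodicity of $g_0$ give $\Gamma$-invariance. Thus $\omega_0$ is admissible and closed.

Now regard $h_j$ as an actual function. As a current, $\bar\partial h_j$ is the $(0,1)$-part of the form $dh_j$ above, plus the residue current $R_j$ of the simple poles on $y_j=y_j^0$. The residues are $\frac2n\Phi(x_j)$, or $\frac2n$ if $j\notin J$. By Stokes' theorem we may replace the $dh_j$ by $-R_j$, one at a time. This gives
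$$S_n=\pm\Big(\frac n{4\pi i}\Big)^d\int_{\mathbb C^d/\Gamma}dx\wedge\omega_0.\tag{4}$$
In the damped case we take the appropriate linear combination of such forms. There $\rho$ is bounded on the support and the integrand is $O(e^{n(C-c|\alpha|^2)})$, so the part outside a large compact set is negligible.

A *cycle* will mean a form $\omega_0+d\gamma$ with $\gamma$ admissible and compactly supported modulo $\Gamma$. Formula (4) holds for every cycle when $n$ is large.

*Step 3: lowering cycles.* Choose a proper smooth function $P\ge0$ on $\mathbb C^d/\Gamma$ that vanishes on a large compact set and grows like a small multiple of $\log|x|$. We can arrange that $|dP|<|dV_m|$ at all noncritical points with $\operatorname{Im}V_m\ge t_0$.

The *level* of a cycle on a set is the supremum of $f_g+P$ over those of its coefficients there with $f_g\ge t_0$. It is $t_0$ if there are none.

**Claim.** *Let $t>t_0$, and let $W$ be an open neighbourhood of the critical points of height $t$. For all small $\delta>0$, every cycle of level $<t+\delta$ can be replaced by one of level $<t+\delta$ on $W$ and $<t-\delta$ off $W$.*

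Consider a point $x$ of the compact set $\{P\le t-t_0+1\}\setminus W$. On a small ball about $x$ we split the admissible elements into finitely many summands and assign a constant vector field to each.

If $e^{x_j}=-1$ for some $j\in J$, use one summand and the field $\partial/\partial\alpha_j$. It preserves admissibility. It decreases $f_g$ and $f_g+P$ at a definite rate, because
$$\partial f_g/\partial\alpha_j=\log|1+e^{x_j}|+\partial\operatorname{Im}Q/\partial\alpha_j.$$

Otherwise use the integers $a_j(x)$ throughout the ball, continuing $L$ analytically. Choose $m_0$ large. Split the expansion of $R$, in each variable, into the part $m_j>m_0$, the part $m_j<-m_0$, and the individual exponents in between. This splitting preserves admissibility and agrees at nearby points. The function $f_g$ is the maximum of the corresponding functions of the summands.

* To a summand with $\pm m_j>m_0$ for some $j$, assign $\mp\partial/\partial\rho_j$. This decreases $f_g$ and $f_g+P$ at a definite rate. It preserves admissibility, because the summand is a Laurent polynomial in $y_j$ on the side $\pm\rho_j\ge0$.
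* To a single monomial $y^m$ with $\operatorname{Im}V_m(x)\ge t_0$ and $\operatorname{Im}V_m(x)+P(x)=t$, assign $-\nabla\operatorname{Im}V_m(x)$. Since $(x,m)$ is not critical, this decreases both functions.
* To any other monomial assign $0$. After shrinking the ball, it either has $f_g<t_0$ throughout or has $f_g+P$ bounded away from $t$.

Multiply each field by a bump function, flow for a short time $s$, and push forward the corresponding component of the cycle. By Cartan's formula the result is a cycle. No coefficient has its value of $f_g$ or $f_g+P$ increased. In the core of the ball, those that contribute a level near $t$ are lowered by at least $cs$, with $c>0$ independent of the cycle.

Cover the compact set by finitely many smaller cores and perform these operations in succession. Take $s$ so small that the total displacement is less than the margin between each smaller core and its core. This proves the Claim for small $\delta<cs/2$.

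Taking $W=\emptyset$, we see that the infimum $t_*$ of the levels of cycles is either $t_0$ or a critical height.

*Step 4: critical points.* Let $t$ be $t_*>t_0$ in (a), or the common height in (b). Near a critical point $(x^*,m^*)$ of height $t$, take holomorphic Morse coordinates $u+iv$ in which $\operatorname{Im}V_{m^*}=t-|u|^2+|v|^2$. Fix a small $r$, and apply the Claim with $W$ given by $|u|,|v|<r/4$. Then push the summands other than $y^{m^*}$ near $x^*$ as in Step 3.

The cycle now has height $<t$, except for its $y^{m^*}$-component $\beta\otimes g^*$ on $W$. Over $|u|<r$, the closed $d$-form $\beta$ is supported in the disc bundle $|v|<\max(|u|,r/4)$. By the Thom isomorphism, $\beta=k\tau+d\gamma$ there. Here $k\in\mathbb C$, $\tau$ is a Thom form supported in $|v|<r/4$, and $\gamma$ has vertically compact support.

Subtract $d(\chi_1\gamma)\otimes g^*$, where $\chi_1(u)$ is a cutoff equal to $1$ on $|u|\le r/2$. The new cycle has height $<t$, apart from $k\tau\otimes g^*$ over $|u|\le r/2$. By Cauchy's theorem this part contributes $\pm k\int_\Delta g^*dx$ to the integral, up to an exponentially smaller error. By Laplace's method, $|\int_\Delta g^*dx|\asymp n^{-d/2}e^{nt/4\pi}$.

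In (a) we have $k\ne0$, since otherwise the cycle would have level $<t_*$. This proves (a).

In (b), let $\Pi$ be the plane $\alpha=\operatorname{Im}x^*$. The coefficient of $y^{m^*}$ in a cycle is a closed scalar form near $\Pi$, and its integral over $\Pi$ is the same for all cycles. On $\Pi$ the function $\operatorname{Im}V_{m^*}$ is strictly convex, with minimum $t$ at $x^*$. (This is the convexity familiar from [AK].) So for the final cycle only $k\tau$ contributes. Since $\Pi$ is locally a graph over the $v$-plane, the integral is $\pm k$.

For $\omega_0$ the integral is $\pm(y^0)^{-m^*}\prod_j w_{j,a_j}$, because the two expansions of $1/(s-1)$ differ by $\sum_{l\in\mathbb Z}s^l$. This proves (b). ∎

## 3. The upper bound

### 3.1 Reduction to a norm estimate

Write the Chekhov–Fock relations as $\mathsf X^a\mathsf X^{a'}=q^{\sigma(a,a')}\mathsf X^{a+a'}$ for $a,a'\in\mathbb Z^E$. Liu's coordinate change at the edge $k$ is a quantum cluster mutation [FG]. It is the change of basis
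$$e_k'=-e_k,\qquad e_j'=e_j+\max(\sigma(e_k,e_j),0)\,e_k,$$
followed by $\mathsf X^a\mapsto\Psi^{-1}\mathsf X^a\Psi$. Here $\Psi$ is a formal function of $\mathsf X^{e_k}$ with $\Psi(q^2X)=(1+qX)\Psi(X)$. In a self-folded triangle one first replaces the generator of the inner edge by the product of the generators of its two edges.

Let $v_t\in\mathbb Z^E$ be the vector $e_k$ at the $t$-th flip. Initial weights $Y$ give
$$X_t=Y^{v_t}\prod_{s<t}(1+X_s)^{-\sigma(v_s,v_t)}.\tag{5}$$
Fix logarithms, independent of $n$, to define $n$-th roots. Our representation has the form $\pi_0(\mathsf X^a)=Y^{a/n}U^a$, with $U^a$ unitary and $U^{na}=1$. Put
$$\gamma_t=(1+X_t)^{1/n},\qquad \pi_t(\mathsf X^a)=\gamma_t^{-\sigma(v_t,a)}\pi_{t-1}(\mathsf X^a),\qquad \pi_{t-1}(\mathsf X^{v_t})=u_tU^{v_t}.$$
Define $\psi_t$ on the $n$-th roots of unity by
$$\gamma_t\psi_t(q^2z)=(1+qu_tz)\psi_t(z),\qquad \prod_z|\psi_t(z)|=1.$$
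Then $\psi_t(U^{v_t})$ intertwines $\pi_{t-1}$, composed with the $t$-th coordinate change, with $\pi_t$. Its determinant has modulus one. Indeed $\sigma(v_t,a)\in\{\pm1,\pm2\}$ for some $a$, so all $n$-th roots of unity occur equally often as eigenvalues of $U^{v_t}$.

An isomorphism of irreducible unitary representations is a multiple of a unitary. Hence $\Lambda_n$ is a unitary operator times
$$T_n=\psi_N(U^{v_N})\cdots\psi_1(U^{v_1}).$$

**Proposition 2.** *For any flip sequence and any nondegenerate weights,*
$$\operatorname{gr}\|T_n\|\le\mathcal V:=\sup_{Y'\text{ nondegenerate}}\ \sum_{t=1}^N\operatorname{vol}(X_t(Y')).$$

**Proof of Theorem A, assuming Proposition 2.** Let $\mathcal V_k$ be the supremum for the $k$-fold repeated flip sequence. The spectral radius of $\Lambda_n$ is at most $\|\Lambda_n^k\|^{1/k}$, and the dimension is polynomial in $n$. So it suffices to show that $\limsup\mathcal V_k/k\le\mathrm{Vol}(M_\varphi)$. We use the Gromov–Thurston argument.

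Let $\mathcal C$ be the complex of real alternating chains on the set of ideal vertices of the universal cover of $S$, modulo $\pi_1S$. The group $\pi_1M_\varphi$ acts on this set, so $\varphi$ acts on $\mathcal C$. The $N$ flips form a chain $z\in\mathcal C_3$.

Label the points of the universal cover of the compact core of $M_\varphi$ equivariantly by ideal vertices, giving each boundary component its own label. This defines a norm non-increasing chain map from relative singular chains to $\mathcal C/(\varphi-1)$. It takes the fundamental class to $[z]$. So for every $\delta>0$,
$$z=z'+\partial z''+(\varphi-1)z''',\qquad v_3\|z'\|_1\le\mathrm{Vol}(M_\varphi)+\delta.$$

Any weights $Y'$, periodic or not, develop to a $\pi_1S$-equivariant map from the ideal vertices to $\mathbb{CP}^1$. Signed volume then defines a cocycle on $\mathcal C$ bounded by $v_3$. Evaluating it on the sum of $k$ consecutive translates of $z$ gives
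$$\mathcal V_k\le k(\mathrm{Vol}(M_\varphi)+\delta)+2v_3\|z'''\|_1.\qquad∎$$

The rest of this section proves Proposition 2.

### 3.2 Cluster variables

Indices that are never mutated do not occur in the $v_t$, so we delete them. Extend $\sigma$ to a unimodular form on $\mathbb Z^E\oplus(\mathbb Z^E)^*$ by $\sigma(v,f)=f(v)$ and $\sigma(f,f')=0$. On $\ell^2((\mathbb Z/n)^E)$ put
$$U^v|m\rangle=q^{\sigma(m,v)}|m-v\rangle,\qquad U^f|m\rangle=q^{2f(m)}|m\rangle.$$
For the $U^v$ this is the twisted regular representation, so it suffices to bound $\|T_n\|$ here. The resulting bound is uniform in the puncture weights. Extend the $\pi_t$ by setting $\pi_0(\mathsf X^f)=U^f$.

There are $E+N$ *edges*: $E$ initial ones, and one created by each flip. The initial and final edges are distinct, and we call all others *interior*. While an edge $e$ exists, its dual basis vector $f_e$ is constant. The monomial $\mathsf C_e=\mathsf X^{f_e}$ is its quantum cluster variable, with exchange relation $\mathsf X^{f_k'}\mapsto\mathsf X^{f_k'}+\mathsf X^{f_k'+e_k}$.

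The vectors $e_i+\sum_j\sigma(e_i,e_j)f_j$ are orthogonal to $\mathbb Z^E$ and give $E$ invertible frozen variables. At each stage, the $E$ cluster variables and the frozen variables generate the quantum torus.

By the quantum Laurent phenomenon [BZ], every $\mathsf C_e$ is a Laurent polynomial over $\mathbb Z[q^{\pm1}]$ in the variables of every stage. Therefore
$$\psi_t(U^{v_t})\,\pi_{t-1}(\mathsf C_e)=\pi_t(\mathsf C_e)\,\psi_t(U^{v_t})\quad\text{for all }e,t.\tag{6}$$
Induction on the exchange relation shows that the lexicographically leading coefficient of $\mathsf C_e$ is positive at $q=1$.

### 3.3 Gaussian matrix coefficients

We use the following facts [H, §3.2]. A sequence of subharmonic functions that is locally bounded above either tends to $-\infty$ locally uniformly or has a subsequence $u_n\to u$ in $L^1_{\rm loc}$. In the second case the gradients also converge in $L^1_{\rm loc}$. Moreover $\limsup\sup_K(u_n-h)\le\sup_K(u-h)$ for compact $K$ and continuous $h$ (Hartogs' lemma).

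Index the matrix entries $\langle m'|T|m\rangle$ of an operator by $k_e=f_e(m)$ for initial edges and $k_e=f_e(m')$ for final edges. Put $\xi=4\pi ik/n$ and define the entire function
$$F[T](p)=\sum_{k\in\mathbb Z^{2E}}T(k)\exp\Big(\frac n{4\pi}\big(\tfrac12\xi\cdot\xi+p\cdot\xi\big)\Big),\qquad p=(p_{\rm in},p_{\rm out})\in\mathbb C^{2E}.$$
The functions $u_n=\frac{4\pi}n\log|F[T_n]|$ are locally bounded above. We shall prove that every subsequential limit $u$ satisfies
$$u(p)\le\mathcal V+\tfrac12|\operatorname{Im}p|^2.\tag{7}$$

This implies Proposition 2. Given $k$ with $|k_e|\le n/2$, put $\tau=4\pi k/n$. The $k$-th Fourier coefficient of $s\mapsto F[T_n](s-i\tau)$ is $T_n(k)e^{n|\tau|^2/8\pi}$. By (7) and Hartogs' lemma, every entry of $T_n$ is then at most $e^{n(\mathcal V+o(1))/4\pi}$.

Fix such a limit $u$ and its subsequence. Right multiplication of $T$ by $U^f$ shifts $p_{\rm in}$ by $4\pi f/n$. Right multiplication by $U^v$ multiplies $F$ by $e^{ip_{\rm in}\cdot v-2\pi|v|^2/n}$ and shifts $p_{\rm in}$ by $\frac{4\pi}n\big(iv+\frac12\sigma(\cdot,v)\big)$.

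Put $\xi(p)=2\,\partial u/\partial p$. Integrating $\partial\log F$ along segments and using the convergence of gradients gives, for fixed $w$,
$$F[T_n](p+4\pi w/n)\big/F[T_n](p)\longrightarrow e^{w\cdot\xi(p)}\quad\text{locally in measure}.$$
Hence $F[T_nU^a]/F[T_n]\to Z_{\rm in}^a$, where
$$Z_{\rm in}^f=e^{f(\xi_{\rm in})},\qquad Z_{\rm in}^v=Y(p)^v:=\exp\big(\tfrac12\sigma(\xi_{\rm in},v)+i(\xi_{\rm in}+p_{\rm in})\cdot v\big).\tag{8}$$
Similarly $F[U^aT_n]/F[T_n]\to Z_{\rm out}^a$. The point $p$ is a fixed linear function of suitable logarithms of $Z_{\rm in}$ and $Z_{\rm out}$.

**Lemma 3.** *For almost every $p$, the weights $Y(p)$ are nondegenerate.*

*Proof.* Apply (6) to the final cluster variables and the frozen variables, and pass to the limit. Almost everywhere, the coordinates of $Z_{\rm out}$ are fixed Laurent polynomials in $Z_{\rm in}\in(\mathbb C^*)^{2E}$. Degeneracy confines $Z_{\rm in}$ to a hypersurface. The corresponding $p$ therefore lie in countably many holomorphic images of varieties of dimension $2E-1$. ∎

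The next lemma is a noncommutative Remez inequality. Constants $C$ are independent of the small parameter $\varepsilon$.

**Lemma 4.** *Let $B_n=\sum_{|a|\le C\varepsilon n}b_aU^a$ with $e^{-C\varepsilon n}\le\max|b_a|\le e^{C\varepsilon n}$. Let $u_\varepsilon$ be a limit of $\frac{4\pi}n\log|F[T_nB_n]|$ along a further subsequence. Then $u_\varepsilon\to u$ in $L^1_{\rm loc}$ as $\varepsilon\to0$.*

*Proof.* The shift formulas and Hartogs' lemma give
$$u_\varepsilon(p)\le\sup_{|p'-p|\le C\varepsilon}u(p')+C\varepsilon.$$

For the converse, note that conjugation by one of the $2E$ initial variables multiplies $U^a$ by some $q^{2l}$, with $|l|\le l_0:=\lceil C\varepsilon n\rceil$. These $2E$ integers $l$ determine $a$. Since $|q^{2l}-1|\ge8|l|/n$ for $|l|\le n/4$, the Lagrange interpolation polynomials for these eigenvalues have $\ell^1$-norm at most $(n/l_0)^{2l_0}$. So for the largest coefficient $b_a$,
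$$b_aU^a=\sum_w\lambda_wU^wB_nU^{-w},\qquad\sum_w|\lambda_w|\le e^{Cn\varepsilon\log(1/\varepsilon)}.$$
Here each $U^w$ is, up to a bounded scalar, a product of $O(\varepsilon n)$ initial variables, with no inverses.

By (6), $T_nU^w=L_wT_n$, where $L_w$ is a Laurent polynomial of degree $O(\varepsilon n)$ and $\ell^1$-norm $e^{O(\varepsilon n)}$. Thus $T_n$ is a combination of operators $U^{w'}T_nB_nU^{w''}$ with $|w'|,|w''|=O(\varepsilon n)$. It follows that
$$u(p)\le\sup_{|p'-p|\le C\varepsilon}u_\varepsilon(p')+C\varepsilon\log(1/\varepsilon).$$
Any limit point of the $u_\varepsilon$ is $\le u$ by upper semicontinuity, and $\ge u$ by Hartogs' lemma. ∎

### 3.4 The damped state sum

Write $\psi_t(z)=\sum_{j\bmod n}\hat\psi_t(j)z^j$. Then
$$qu_t\,\hat\psi_t(j-1)=(\gamma_tq^{2j}-1)\hat\psi_t(j).$$
By (2),
$$\hat\psi_t(j)=C_{t,n}\,\Phi(x_t)\,q^{-j^2}(u_t/\gamma_t)^j,\qquad x_t=\pi i-\frac{\log(1+X_t)+2\pi i+4\pi ij}{n}.$$
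On this lattice $y_t^2=-(1+X_t)^{-1}\ne-1$. Parseval's identity and (3) give $|C_{t,n}|=e^{o(n)}$.

An entry of $T_n$ is a sum over paths $m^{(t)}=m^{(t-1)}-j_tv_t$ of
$$\prod_t\hat\psi_t(j_t)\,q^{\sigma(m^{(t-1)},\,j_tv_t)}.\tag{9}$$
Put $k_e=f_e(m^{(t)})$ for any stage $t$ at which $e$ exists. The change of variables $(m^{(0)},j)\mapsto(k_e)$ is unitriangular over $\mathbb Z$.

Fix a ball $\Omega\subset\mathbb C^{2E}$ and parameters $0<\eta\le\varepsilon$. For interior edges set $\eta_e=\eta$ and $p_e=\varepsilon+\eta z_e$, with $|z_e|\le10$. For the other edges set $\eta_e=1$. Let
$$W_e(\xi)=\exp\Big(\frac n{4\pi}\big(\tfrac12\eta_e\xi^2+p_e\xi\big)\Big),\qquad \xi_e=4\pi ik_e/n.$$
Define $S_n(p)$ by summing (9) over all $k\in\mathbb Z^{E+N}$. Use the weight $W_e(\xi_e)$ for initial and final edges, and $W_e(\xi_e)+W_e(\xi_e+2\pi i)$ for interior edges. The second term ensures that only integral powers of cluster variables occur below.

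**Lemma 5.** *Let $\eta$ be small in terms of $\varepsilon$ and $\Omega$. For each $z$ in a set of positive measure there is a further subsequence along which $S_n=F[T_nB_n]+O(1)$ on $\Omega$, with $B_n$ as in Lemma 4.*

*Proof.* For interior $e$, summing over $k_e$ in a residue class modulo $n$ produces $\sum_{l\in\mathbb Z}W_e(\xi_e+2\pi il)$. By Poisson summation this equals $\sum_{K\in\mathbb Z}g_e(K)q^{2Kk_e}$, where
$$g_e(K)=\sqrt{\frac2{n\eta}}\exp\Big(Kz_e-\frac{n(\eta z_e^2+2\varepsilon z_e)}{8\pi}-\frac{n(\varepsilon-4\pi K/n)^2}{8\pi\eta}\Big).$$
For small $\eta$, the terms in which some $4\pi K_e/n$ lies outside $[0,2\varepsilon]$ contribute $O(1)$.

In the remaining terms, $q^{2K_ek_e}$ inserts a nonnegative power of $\mathsf C_e$, up to a scalar bounded above and below. Move these powers to the right using (6). We obtain $F[T_nB_n]$, where $B_n$ is a combination of ordered products $\pi_0(\mathsf C^K)$. It has degree $O(\varepsilon n)$ and coefficients at most $e^{C\varepsilon n}$.

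Let each $K^0_e$ be the integer nearest $n\varepsilon/4\pi$. Let $b_n(z)$ be the coefficient in $B_n$ of the leading monomial of $\mathsf C^{K^0}$. Up to a factor $e^{O(\varepsilon n)}$, it is a polynomial in the $e^{z_e}$. Its coefficient of $e^{K^0\cdot z}$ has modulus at least $e^{-C\varepsilon n}$, because leading coefficients multiply and are nonzero at $q=1$. So $|b_n|\ge e^{-C\varepsilon n}$ at some point with all $z_e\in[0,2\pi i]$.

The sub-mean value inequality and the upper bound now give $|b_n|\ge e^{-C'\varepsilon n}$ on at least half of a unit polydisc. The points lying in infinitely many of these sets form a set of positive measure. ∎

### 3.5 Proof of (7)

Use the variables $x_t$ and $\xi^{(0)}=4\pi im^{(0)}/n$. Put $\zeta_t=\pi i-x_t$. From now on let $\xi_e=f_e(\xi^{(0)}-\sum_{s\le t}\zeta_sv_s)$ for an edge existing at stage $t$. This changes $\xi_e$ by a constant multiple of $1/n$, which affects only the linear form $\ell$ and a bounded factor.

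Up to a factor $e^{o(n)}$, the product of (9) with $\prod_e W_e$ is a function $g_0$ as in Section 2, with
$$Q=Q_0+i\sum_e\big(\tfrac12\eta_e\xi_e^2+p_e\xi_e\big),$$
$$Q_0=-\tfrac12\sum_t\zeta_t^2+\tfrac12\sigma\Big(\xi^{(0)},\sum_t\zeta_tv_t\Big)-\tfrac12\sum_{s<t}\zeta_s\zeta_t\,\sigma(v_s,v_t).$$

Translating interior variables $\xi_e$ by $2\pi i$ changes $\zeta$ by $2\pi il$, where $l\in\mathbb Z^N$ and $\sum l_tv_t=0$. The coefficient of $\zeta_t$ in the resulting change of $Q_0$ is
$$-2\pi i\Big(l_t+\sum_{s<t}l_s\sigma(v_s,v_t)\Big)\in2\pi i\mathbb Z,$$
and the coefficient of $\xi^{(0)}$ is zero. So the undamped summand is multiplied by a rational function of $y$ that is independent of $n$. The terms containing $W_e(\xi_e+2\pi i)$ are therefore constant multiples of sums of the same $g_0$ over translated lattices. We are in the damped case.

Put $\tilde X_t=e^{\zeta_t}-1$. In one variable,
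$$\operatorname{Im}L(x)-\rho\,\partial_\rho\operatorname{Im}L(x)=D(-e^{-x}).\tag{10}$$
Since $\operatorname{Im}Q_0$ is linear in $\rho$, we get
$$\operatorname{Im}V_m-\rho\cdot\partial_\rho\operatorname{Im}V_m=\sum_t\operatorname{vol}(\tilde X_t)-\sum_e\big(\tfrac12\eta_e|\xi_e|^2+\operatorname{Im}p_e\operatorname{Im}\xi_e\big).\tag{11}$$
The right side tends to $-\infty$ as $|x|\to\infty$. This gives the compactness hypothesis of Proposition 1 with $t_0=0$.

The other hypotheses of Proposition 1(a) hold for almost every $(p_e)\in\mathbb C^{E+N}$. Indeed, for each $a$ and $m$ the critical equation expresses $(p_e)$ as a holomorphic function of $x$. By Sard's theorem, the critical points are almost always nondegenerate and off the excluded hyperplanes. They form countably many local branches, and along each branch
$$2\,\partial(\text{height})/\partial p_e=\xi_e.\tag{12}$$
Distinct branches thus have distinct gradients, so their heights agree only on a null set.

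Choose $z$ as in Lemma 5 so that these properties hold for almost every $p\in\Omega$, and form $u_\varepsilon$. By Proposition 1(a), at almost every $p$ with $u_\varepsilon(p)>0$, the value $u_\varepsilon(p)$ is the height of a critical point. Sobolev functions that agree on a set have equal gradients almost everywhere on it. So by (12), the initial and final coordinates $\xi_e$ of that critical point are $2\,\partial u_\varepsilon/\partial p_e$.

By Lemma 4, along some sequence $\varepsilon\to0$ the functions $u_\varepsilon$ and their gradients converge almost everywhere to $u$ and its gradient. Fix a point $p$ outside all the exceptional sets, including that of Lemma 3, with $u(p)>0$. The initial coordinates of the chosen critical points tend to $\xi_{\rm in}(p)$. Their heights are positive, so (11) gives $\eta\xi_e=O(\sqrt\eta)$ for interior $e$.

Differentiate $V_m$ along $\partial/\partial\zeta_t+v_t\cdot\partial/\partial\xi^{(0)}$. This vector changes only the $\xi_e$ of edges created before the $t$-th flip, including the initial edges. Exponentiating the critical equation gives
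$$\tilde X_t=\exp\Big(\tfrac12\sigma(\xi^{(0)},v_t)+i\sum_{e\text{ before }t}(\eta_e\xi_e+p_e)f_e(v_t)\Big)\prod_{s<t}(1+\tilde X_s)^{-\sigma(v_s,v_t)}.$$
A final edge in this sum has $f_e(v_t)=0$, and the terms of interior edges tend to $0$. By (8), the exponential tends to $Y(p)^{v_t}$.

Since $Y(p)$ is nondegenerate, comparison with (5) shows inductively that $\tilde X_t\to X_t(Y(p))$. Completing squares in (11) gives
$$u_\varepsilon(p)\le\sum_t\operatorname{vol}(\tilde X_t)+\tfrac12|\operatorname{Im}p|^2+O(\eta),$$
and (7) follows at $p$.

Where $u\le0$, (7) holds because $\mathcal V\ge0$. Thus (7) holds almost everywhere, and hence everywhere by subharmonicity. This proves Proposition 2 and Theorem A. ∎

## 4. Once-punctured torus bundles

### 4.1 The state sum

Let $\mathsf X_t$, $t\in\mathbb Z$, be the operator of the edge removed at the $t$-th flip, so that $\Lambda_n\mathsf X_{t+N}=\mathsf X_t\Lambda_n$. Fix the signs by $\mathsf X_t\mathsf X_{t+1}=q^{-4\epsilon_t}\mathsf X_{t+1}\mathsf X_t$. The representation has dimension $n$. Each $n$-th root $\xi$ of $X_t$ is a simple eigenvalue of $\mathsf X_t$, with projector $P_t(\xi)$. Thus
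$$\operatorname{Tr}\Lambda_n=\sum_\xi F(\xi),\qquad F(\xi)=\operatorname{Tr}\big(\Lambda_nP_N(\xi_N)\cdots P_1(\xi_1)\big).$$

Let $\mathsf Y,\mathsf Z$ be the other two generators before the $t$-th flip, and $\mathsf Y',\mathsf Z'$ those after it, with $\mathsf X_t\mathsf Y=q^{-4}\mathsf Y\mathsf X_t$. Case 8 of Liu's formulas reads
$$\mathsf Y'=(1+q\mathsf X_t)(1+q^3\mathsf X_t)\mathsf Y.$$
The operator $\mathsf X_{t-1}^{-1}$ is $\mathsf Y$ or $\mathsf Z$ according as $\epsilon_{t-1}=1$ or $-1$. Likewise $\mathsf X_{t+1}$ is $\mathsf Y'$ or $\mathsf Z'$ according as $\epsilon_t=1$ or $-1$. The central element gives
$$\mathsf Y=e^{\theta/n}q^{-2}\mathsf X_t^{-1}\mathsf Z^{-1},\qquad \mathsf Y'=e^{\theta/n}q^{-2}\mathsf Z'^{-1}\mathsf X_t.$$
Insert the identity $\mathsf Y'P_t(q^4\xi_t)=(1+q\xi_t)(1+q^3\xi_t)P_t(\xi_t)\mathsf Y$ between the neighbouring projectors. This gives
$$\frac{F(\dots,q^4\xi_t,\dots)}{F(\xi)}=\frac{(1+q\xi_t)(1+q^3\xi_t)}{q^{2G_{tt}}\,e^{\theta b_t/n}\prod_s\xi_s^{G_{ts}}}.\tag{13}$$
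The same computation at $q=1$ gives the equations for periodic weights:
$$(1+X_t)^2=e^{\theta b_t}\prod_sX_s^{G_{ts}}.\tag{14}$$

We use Guéritaud's theorem [Gu] in the following form, with parameters twice his. On the polytope
$$\mathcal W=\{w\in\mathbb R^N:\ 0\le(Gw)_t/2\le w_t\le\pi\},$$
sum the volumes of the ideal tetrahedra with angles $\pi-w_t$, $(Gw)_t/2$ and $w_t-(Gw)_t/2$. This sum attains its maximum $\mathrm{Vol}(M_\varphi)$ at a single point $w^*$, which is interior. The complete structure has weights $e^{x^*_t}$, where
$$\operatorname{Im}x^*=w^*,\qquad 2\operatorname{Log}(1+e^{x_t^*})=(Gx^*)_t.$$
The opposite orientation convention gives the complex conjugate weights. Our argument covers both components.

We can now prove (1). By (14) it holds up to signs, and these are constant along continuous paths of $(A,\theta)$. It holds exactly for $\theta=2\pi i$ and $A=x^*$ or $\overline{x^*}$, because $b_t\equiv G_{tt}\pmod2$. Adding $2\pi i$ to $\theta$ changes the signs by $(-1)^{b_t}$. This can be corrected by changing $A$, since over $\mathbb F_2$ the diagonal of a symmetric matrix lies in its image.

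Put $y^0_t=e^{A_t/2}$ and
$$g_0(x)=\exp\Big(-\frac{n\,x\cdot Gx}{16\pi i}-\frac{\theta\,b\cdot x}{8\pi i}\Big)\prod_t\Phi(x_t).$$
By (2), condition (1) says exactly that $g_0$ is $4\pi i$-periodic on $\{y=y^0\}$. With $\xi_t=e^{x_t}$, the function $g_0$ also satisfies (13). Since $q^4$ has order $n$, $F$ is a constant multiple of $g_0$.

To find the constant, note that $F$ is a product of entries of $N$ transition matrices between consecutive eigenbases. Each is a Fourier matrix multiplied on both sides by diagonal matrices, and the product of their determinants has modulus $|\det\Lambda_n|=1$. So $|F|$ has geometric mean $n^{-N/2}$. By (3), $|g_0|$ has geometric mean $e^{o(n)}$. Therefore
$$|\operatorname{Tr}\Lambda_n|=e^{o(n)}|S_n|,\tag{15}$$
where $S_n$ is the periodic sum of Section 2 with $Q=-x\cdot Gx/4$.

### 4.2 Degenerate solutions

We use volume rigidity [Fr]: a solution of the gluing equations of a cusped hyperbolic manifold has total signed volume at most the hyperbolic volume, with equality only for the solution given by the complete structure.

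**Lemma 6.** *There is $\delta>0$ with the following property. If a sequence $X$ leaves every compact subset of $(\mathbb C^*)^N$, and $(1+X_t)^2\big/\prod_sX_s^{G_{ts}}\to1$ for all $t$, then*
$$\limsup\sum_t\operatorname{vol}(X_t)\le\mathrm{Vol}(M_\varphi)-\delta.$$

*Proof.* Pass to a subsequence along which each $X_t$ converges in $\mathbb{CP}^1$. Let $I$ be the set of $t\in\mathbb Z$ with $X_t\to-1$. For $t\notin I$, the numbers $l_t=\log|X_t|$ satisfy
$$(Gl)_t=2\max(l_t,0)\tag{16}$$
up to a bounded error.

An exact nonzero solution of (16) lists the shear coordinates of a measured lamination on the successively flipped edges. Such a coordinate is the difference of the intersection numbers with the other two edges. It vanishes only if the lamination has the slope of the edge removed or created by that flip. Each slope is created at most once and removed at most once, so the solution has at most two zeros.

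The solution cannot be $N$-periodic, because $\varphi$ fixes no nonzero measured lamination. Rescaling $l$ therefore shows that $I\ne\emptyset$.

Let $s<s'$ be consecutive elements of $I$. If $l_{s+1}$ is unbounded, rescaling gives a nonzero solution of (16) that vanishes at $s$ and $s'$, hence nowhere between them. Then $X_t\to0$ or $\infty$ for $s<t<s'$, and this segment contributes volume $0$.

Otherwise the segment converges to an exact solution of the equations for $s<t<s'$, with $X_s=X_{s'}=-1$. There are two cases.

*The signs $\epsilon_s,\dots,\epsilon_{s'-1}$ are equal.* After inverting the $X_t$ if necessary, we can choose square roots $r_t$ with $r_{t-1}r_{t+1}=1+r_t^2$. Then $r_{t-1}+r_{t+1}=\tau r_t$ for a constant $\tau$. This linear recursion extends with $r_{s-1}=r_{s'+1}=0$. So $\tau$ is an eigenvalue of a real symmetric matrix. All $X_t$ are then real, and the segment contributes $0$.

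*Both signs occur.* Two copies of each tetrahedron then solve the gluing equations of the Sakuma–Weeks triangulation of a two-bridge link complement. The weights $-1$ are the folds at its two clasps. By Futer's appendix to [Gu], this link is hyperbolic. Its complete structure is given by the angle formulas above, for parameters $w_t$ with $w_s=w_{s'}=\pi$. By volume rigidity, the segment contributes at most the volume of these parameters.

Use these parameters on segments of the last kind, and put $w_t=\pi$ everywhere else. The inequalities defining $\mathcal W$ are automatic at any $t$ with $w_t=\pi$. We obtain a point of $\partial\mathcal W$ whose volume bounds the limit. The maximum over $\partial\mathcal W$ is less than $\mathrm{Vol}(M_\varphi)$. ∎

### 4.3 Proof of Theorem B

By (10),
$$\operatorname{Im}V_m=\sum_t\operatorname{vol}(e^{x_t})+\rho\cdot\partial_\rho\operatorname{Im}V_m,\qquad \frac{\partial V_m}{\partial x_t}=\operatorname{Log}(1+e^{x_t})-\tfrac12(Gx)_t+2\pi im_t.$$
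So Lemma 6 gives the compactness hypothesis of Proposition 1 for $t_0$ slightly below $\mathrm{Vol}(M_\varphi)$.

Critical points solve the gluing equations of $M_\varphi$. By volume rigidity, their heights are at most $\mathrm{Vol}(M_\varphi)$. Equality holds exactly at
$$x=x^*+2\pi ia,\qquad m=Ga/2,\qquad a\in\{0,1\}^N,\quad Ga\in2\mathbb Z^N.$$
These points are nondegenerate, because the imaginary part of the Hessian is diagonal and positive. By compactness, they are the only critical points of height $\ge t_0$ once $t_0$ is close enough to $\mathrm{Vol}(M_\varphi)$.

Apply Proposition 1(b). We have $w_{t,0}=1$ and $w_{t,1}=1-\iota e^{A_t/2}$. After the substitution $x=x'+2\pi ia$, the integrand belonging to $a$ becomes exactly
$$g_0(x')\cdot\iota^{\,a\cdot Ga/2}\,e^{-a\cdot(GA+\theta b)/4}\prod_{a_t=1}(1-\iota e^{A_t/2}).$$
Hence, for some $\delta>0$,
$$S_n=\pm\,c(\iota)\Big(\frac n{4\pi i}\Big)^N\int_\Delta g_0\,dx+O\big(e^{n(\mathrm{Vol}(M_\varphi)-\delta)/4\pi}\big),$$
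where $\Delta$ is the steepest descent disc at $x^*$. The integral has modulus $\asymp n^{-N/2}e^{n\mathrm{Vol}(M_\varphi)/4\pi}$. Together with (15), this proves Theorem B. ∎

### 4.4 Proof of Corollary C

**Part 1.** Let $s_t\in H_1(S;\mathbb F_2)$ be the slope, modulo $2$, of the edge flipped at time $t$. Consecutive $s_t$ form a basis, and $s_{t+1}=s_{t-1}+G_{tt}s_t$. So the solutions of $Ga\equiv0\pmod 2$ are the sequences $a_t=\lambda(s_t)$, where $\lambda$ is a $\varphi$-invariant linear form.

If the trace of $\varphi$ is odd, then $\varphi-1$ is invertible modulo $2$. Only $a=0$ occurs, and $c(\pm i)=1$.

**Part 2.** For $\epsilon=(1,-1,-1,1)$ we have
$$G=\begin{pmatrix}0&1&0&1\\1&1&-1&0\\0&-1&2&-1\\1&0&-1&1\end{pmatrix},\qquad b=(0,1,0,-1),\qquad e^{x^*}=\Big(-1+i,\ i,\ \frac{-1+i}2,\ i\Big).$$
Take $\theta=2\pi i$ and $A=x^*$. With $\zeta=e^{\pi i/4}$ and $r=2^{1/4}e^{3\pi i/8}$, we have $e^{A/2}=(r,\zeta,r/\sqrt2,\zeta)$. For $\iota=\pm i$, the four terms of $c(\iota)$ are as follows.

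| $a$ | $Ga$ | term |
|---|---|---|
| $(0,0,0,0)$ | $(0,0,0,0)$ | $1$ |
| $(1,0,1,0)$ | $(0,0,2,0)$ | $(1+\sqrt2)\big(1\pm(1-\zeta)r\big)$ |
| $(1,1,0,1)$ | $(2,2,-2,2)$ | $(1\pm\sqrt2)(\zeta r\mp\zeta^{-1})$ |
| $(0,1,1,1)$ | $(2,0,0,0)$ | $-(1\pm\sqrt2)(r\pm\zeta)$ |

Since $\zeta+\zeta^{-1}=\sqrt2$,
$$c(i)=1+(1+\sqrt2)(1-\sqrt2)=0,\qquad c(-i)=2\sqrt2-2^{9/4}\sin\frac\pi8\approx1.008.$$
For the conjugate weights the two values are exchanged, because $a\cdot b=0$ in every row.

By Theorem B, $\frac{4\pi}n\log|\operatorname{Tr}\Lambda_n|$ tends to $\mathrm{Vol}(M_\varphi)$ along one odd residue class modulo $4$. Along the other, its upper limit is strictly smaller. ∎
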